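\documentclass[a4paper,12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}

\title{\bf The Baik--Rains Transition for the Semi-infinite TASEP with a Complex Boundary Mechanism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the totally asymmetric exclusion process on the half-line when particles are supplied by a finite range mechanism which reacts to the configuration. The model is not exactly solvable, and the feedback destroys subadditivity. For every irreducible mechanism, attractive or not, we show that the number of particles obeys one of three regimes. If the flux is below $1/4$, its fluctuations are Gaussian and of order $t^{1/2}$. If the flux is $1/4$, they are of order $t^{1/3}$, and they either converge to the GSE Tracy--Widom law or stay away from it. The Gaussian and GSE regimes are stable under perturbations of the rates. For attractive mechanisms, including the example of Sonigo, the transition is sharp: when a Poisson source of growing intensity is added, a single critical point separates these two regimes, and the flux has a singularity of finite order there. The main tool is a representation of the flux by second class particles in which the past of the mechanism is replaced by that of a Poisson source.
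\end{abstract}

\section{Introduction}

The totally asymmetric simple exclusion process (TASEP) on $\{1,2,\dots\}$ is the Markov process in which every particle jumps one step to the right at rate $1$, provided the target site is empty. The particles have to be supplied at the boundary. In the TASEP($\lambda$) they are created at site $1$, when it is empty, at a constant rate $\lambda$.

Throughout the paper, $N_t$ is the number of particles at time $t$ for the process started from the empty configuration. By Liggett's ergodic theorem \cite{Lig}, the flux of the TASEP($\lambda$) is $\lambda(1-\lambda)$ for $\lambda\le 1/2$ and $1/4$ for $\lambda\ge1/2$. The fluctuations reveal a finer picture, discovered by Baik and Rains \cite{BR} in related models. Put
\[
\chi_t:=\frac{t/4-N_t}{2^{-4/3}t^{1/3}} .
\]

\begin{theo}[Baik, Barraquand, Corwin and Suidan {\cite[Theorem 1.3]{BBCS}}]\label{BBCS}
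Consider the TASEP($\lambda$). If $\lambda<1/2$, then $N_t$ has Gaussian fluctuations of order $t^{1/2}$. If $\lambda=1/2$, then $\chi_t$ converges in law to the GOE Tracy--Widom distribution. If $\lambda>1/2$, it converges to the GSE Tracy--Widom distribution.
\end{theo}

We normalize these laws as in \cite{BBCS}. The theorem rests on exact formulas, as do its analogues for other models \cite{He,IMS} and its extension to the half-space directed landscape \cite{DZ}.

One expects the picture not to depend on the way particles are supplied. A natural class in which to test this was introduced by Grosskinsky \cite{Gro}. Fix $R\ge1$, call $S_R:=\{1,\dots,R\}$ the \emph{box}, and let $X_R:=\{0,1\}^{S_R}$. A \emph{mechanism} is a family of rates $d_{\xi,\xi'}\geq 0$ on $X_R$, and the corresponding process has generator
\begin{equation}\label{gen}
\begin{split}
\Omega f(\eta):={}&\sum_{x\ge1}\eta(x)(1-\eta(x+1))\,[f(\eta_{x,x+1})-f(\eta)]\\
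&+\sum_{\xi,\xi'\in X_R}d_{\xi,\xi'}\mathbf 1_{\eta|_{S_R}=\xi}\,[f(\eta^{\xi'})-f(\eta)],
\end{split}
\end{equation}
where $\eta_{x,x+1}$ is $\eta$ after a jump from $x$ to $x+1$, and $\eta^{\xi'}$ is $\eta$ with the content of the box replaced by $\xi'$. Sonigo \cite{Son} studied attractive mechanisms, and in particular creation at site $1$ at rate $\lambda+\epsilon\eta(2)$. For $\lambda+\epsilon<1/2$ he proved a law of large numbers and computed the flux to first order in $\epsilon$, in terms of the survival probability of a second class particle. As far as we know, the fluctuations of \eqref{gen} have not been determined outside solvable cases.

Other non-solvable defects have been studied by geometric methods, notably the slow bond \cite{BSS,BSaS,SSZ} and pinned half-space polymers \cite{Gin}. There the defect is a fixed random environment, so that passage times are superadditive. In \eqref{gen} the boundary responds to the traffic, and a delay can make later particles enter sooner. This happens already in Sonigo's example.

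\bigskip

The \emph{box chain} is the Markov chain on $X_R$ which performs the transitions $d_{\xi,\xi'}$ and the TASEP jumps inside the box. We consider two classes of mechanisms.
\begin{itemize}
\item A mechanism is \emph{irreducible} if its box chain is irreducible. This holds for an open and dense set of rates.
\item A mechanism is a \emph{pure source} if it only creates particles at site $1$, at a rate $\alpha(\eta(2),\dots,\eta(R))$ which is positive and non-decreasing. Sonigo's example is of this kind.
\end{itemize}
We call a mechanism \emph{attractive} if the chain on $X_R$ with rates $d_{\xi,\xi'}$ is stochastically monotone.

Section \ref{sHarris} contains the graphical construction and the basic facts on second class particles. Section \ref{sLow} deals with fluxes below $1/4$, Section \ref{sMax} with the maximal flux, Section \ref{sAttr} with sharpness, and Section \ref{sPure} with the changes needed for pure sources. Our main results are the following.

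\begin{theo}\label{main}
Let the mechanism be irreducible or a pure source. Then $N_t/t$ converges almost surely to a constant $j\in(0,1/4]$, and exactly one of the following holds.
\begin{itemize}
\item[(a)] $j<1/4$, and $(N_t-jt)/\sqrt t$ converges in law to a non-degenerate centered Gaussian.
\item[(b)] $j=1/4$, and $\chi_t$ converges in law to the GSE distribution.
\item[(c)] $j=1/4$, and every limit point of the law of $\chi_t$ is stochastically larger than, and different from, the GSE distribution.
\end{itemize}
In cases (b) and (c), $\sup_{t\ge1}\EE e^{c|\chi_t|}<\infty$ for some $c>0$, and the variance of $N_t$ is of exact order $t^{2/3}$. Within each of the two classes, (a) and (b) are open conditions on the rates.
\end{theo}

\begin{theo}\label{sharp}
Add to an attractive mechanism a Poisson source of intensity $\theta>0$ at site $1$, and suppose that the result is irreducible or a pure source. There is $\theta_c\in[0,\infty]$ such that (a) holds for $\theta<\theta_c$ and (b) holds for $\theta>\theta_c$. If $0<\theta_c<\infty$, then (c) holds at $\theta_c$, and there are $c,C,\beta\in(0,\infty)$ such that, for $\theta<\theta_c$ close to $\theta_c$,
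\begin{equation}\label{order}
c(\theta_c-\theta)^{\beta}\le \tfrac14-j(\theta)\le C(\theta_c-\theta)^{4/3}.
\end{equation}
\end{theo}

Without attractiveness we have the following form of sharpness.

\begin{theo}\label{second}
Let the mechanism be irreducible or a pure source, with $j=1/4$. Create second class particles at site $R+1$ at a rate $\varepsilon>0$. The mechanism and the first class particles regard them as holes, and one of them is removed when a particle jumps onto it from site $R$. Then the total number of particles has the GSE fluctuations of case (b).
\end{theo}

For Sonigo's example, Theorem \ref{sharp} gives a critical intensity $\lambda_c(\epsilon)$, which lies between $1/2-\epsilon$ and $1/2$ by comparison with Poisson sources. All three cases also occur among irreducible mechanisms. For instance, flip each site of the box at a small rate. The product measure of density $1/2$ is then invariant when $\theta=1/2$, so $0<\theta_c\le1/2$. By openness, (b) holds on an open set of mechanisms, attractive or not.

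In case (b) we prove more: the process can be coupled with a Poisson-fed TASEP so that they differ at $O(t^{1/3}/\log t)$ sites on average. Limit theorems for the whole height function therefore carry over. We do not identify the limit in case (c), which should be the GOE distribution, nor the exponent in \eqref{order}, which should be $2$. We also do not prove that (c) has measure zero among non-attractive mechanisms.

Two ideas are behind the proofs. First, the lag of the process behind a fast Poisson source is a number of surviving second class particles, each launched in the past of the \emph{Poisson} source. While such a particle survives, it shields the mechanism from everything that happened before. This bounds the lag from any initial state by the lag in a stationary state, and replaces subadditivity. Second, it is expensive for a path to touch the boundary at many scales. The idea of adding up local improvements of a path over scales comes from Basu, Sidoravicius and Sly \cite{BSS}. The use of survival probabilities to differentiate the flux comes from \cite{Son}.

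\section{The Harris construction}\label{sHarris}

\subsection{The wall}

We call the bond $(R,R+1)$ the \emph{wall}, and write $\xi_t:=\eta_t|_{S_R}$ and $\zeta_t(x):=\eta_t(R+x)$ for $x\ge1$. Fix $\Lambda\ge2$. Following Harris \cite{Har}, take independent Poisson processes, whose points we call rings:
\begin{itemize}
\item one process for each transition of the box chain, with the rate of that transition;
\item processes $\cN_x$, $x\ge1$, of rate $1$, for the jumps from $x$ to $x+1$ in $\zeta$;
\item a process $\cN_0$ of rate $\Lambda$, whose rings carry independent uniform marks in $[0,\Lambda]$.
\end{itemize}
A ring of $\cN_0$ is \emph{missed} if its mark exceeds $1$ or if site $R$ is empty. At any other ring of $\cN_0$ the particle at $R$ crosses the wall, provided $\zeta(1)=0$. Let $\cM$ be the set of missed rings and $J_t$ the number of crossings up to time $t$. From the empty configuration, $|N_t-J_t|\le R$.

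For $M\subset\cN_0$, the \emph{$M$-evolution} is the TASEP in which particles are injected at site $1$ at the rings of $\cN_0\setminus M$. It is increasing in the initial configuration and decreasing in $M$. The process $\zeta$ is an $\cM$-evolution, and the $\emptyset$-evolution is a TASEP($\Lambda$).

We encode a configuration $\zeta$ by a \emph{profile} $h$ on $\{0,1,\dots\}$ with $h(x)-h(x-1)=1-2\zeta(x)$, and we let $h(0)$ grow by $2$ at each injection. Put $\bar h:=h-h(0)$. Adding particles lowers $\bar h$. A ring of $\cN_x$, $x\ge1$, replaces $h(x)$ by $1+\min(h(x-1),h(x+1))$, and a ring of $\cN_0\setminus M$ replaces $h(0)$ by $1+h(1)$.

An \emph{$M$-path} from $(y,s)$ to $(x,t)$ is a right-continuous step function $\pi:[s,t]\to\{0,1,\dots\}$ with $\pi(s-)=y$ and $\pi(t)=x$ which avoids the rings. This means that $\pi(u-)\ne z$ for each $u\in\cN_z\cap(s,t]$, unless $z=0$ and $u\in M$. Its \emph{cost} is its total variation. Let $m_M(x,s;t)$ be the least cost from $(x,s)$ to $(0,t)$. Induction over the rings gives the usual variational formula (see \cite{Sep,DZ}) for the $M$-evolution:
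\begin{equation}\label{var}
h_t(0)=\min_{x\ge0}\,[h_s(x)+m_M(x,s;t)].
\end{equation}
We write
\[
m(s,t):=m_{\cM}(0,s;t),\qquad a(s,t):=m_\emptyset(0,s;t).
\]
Both satisfy the triangle inequality. Moreover $a(s,t)/2$ is the number of particles at time $t$ in the TASEP($\Lambda$) started empty at time $s$. We denote the profile of this process by $g^s$. From now on, $h$ denotes the profile of $\zeta$.

\begin{lemm}\label{planar}
The difference $m_M(x,s;t)-m_M(0,s;t)$ is non-decreasing in $M$ and non-increasing in $t$.
\end{lemm}

\begin{proof}
Let $M\subset M'$. Let $\pi$ be optimal for $m_{M'}(x,s;t)$ and $\pi'$ be optimal for $m_M(0,s;t)$. Then $\pi\vee\pi'$ is an $M$-path from $(x,s)$ and $\pi\wedge\pi'$ is an $M'$-path from $(0,s)$. Their total cost is at most that of $\pi$ and $\pi'$, which proves the first claim. The second is a special case, because adding $\cN_0\cap(t',t]$ to $M$ turns $m_M(\cdot,s;t)$ into $m_M(\cdot,s;t')$.
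\end{proof}

\subsection{Second class particles}

We say that a profile $g$ \emph{survives on $(s,t]$ with $M$} if
\begin{equation}\label{surv}
g(0)+m_M(0,s;t)<g(x)+m_M(x,s;t)\qquad\text{for all }x\ge1 .
\end{equation}
The two sides have the same parity. So \eqref{surv} says that site $1$ is empty, and that putting a particle there at time $s$ raises the height at $(0,t)$ by $2$. In other words, this second class particle is still present at time $t$. By Lemma \ref{planar}, survival is preserved if we increase $\bar g$, increase $M$ or decrease $t$.

We say that $(u,v)$ is \emph{tight} if $h_v(0)=h_u(0)+m(u,v)$. By the same lemma, $(u,v')$ is then tight for all $v'\in[u,v]$.

\begin{lemm}\label{tele}
Let $g$ and $g^M$ be the $\emptyset$-evolution and the $M$-evolution of the same profile at time $u$. Then
\[
g_v(0)-g^M_v(0)=2\,\#\{s\in M\cap(u,v]:\ g_{s-}\text{ survives on }(s,v]\text{ with }M\}.
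\]
\end{lemm}

\begin{proof}
Remove the points of $M\cap(u,v]$ from $M$ one at a time, in increasing order. When $s$ is removed, the profile just before time $s$ is $g_{s-}$. The height at $(0,v)$ then grows by $2$ if $g_{s-}$ survives, and is unchanged otherwise.
\end{proof}

The \emph{fresh process} from $(s,\xi)$ is the process \eqref{gen} started at time $s$ with box $\xi$ and no other particle, using the same rings. Let $\cM^{s,\xi}$ be its set of missed rings.

\begin{lemm}\label{restart}
Suppose that the minimum in \eqref{var} is attained at $x=0$, either for $M=\cM$ or for $M=\cM^{s,\xi_s}$. Then the process and the fresh process from $(s,\xi_s)$ have the same boxes, crossings and missed rings during $(s,t]$.
\end{lemm}

\begin{proof}
By Lemma \ref{planar}, the $M$-evolutions of $h_s$ and of the empty profile have the same injection times up to $t$. Suppose that $\tau\le t$ is the first time at which one of the two processes has a crossing and the other does not. Their boxes agree before $\tau$, so both have $M$ as their set of missed rings on $(s,\tau]$. They therefore coincide up to time $\tau$ with the two $M$-evolutions above, which is a contradiction.
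\end{proof}

In particular, if $\bar g\le\bar h_s$, then $g$ survives on $(s,t]$ with $\cM$ if and only if it does so with $\cM^{s,\xi_s}$. Given the past, this has probability $Q(\xi_s,g,t-s)$, where
\[
Q(\xi,g,u):=\PP\big[g\text{ survives on }(0,u]\text{ with }\cM^{0,\xi}\big].
\]
The function $Q$ is non-decreasing in $\bar g$ and non-increasing in $u$.

\subsection{Estimates without boundary mechanism}

Add independent processes $\cN_x$, $x<0$, of rate $1$. For an interval $V$ of $\ZZ$, let $w_V((y,s),(x,t))$ be the least cost of a path which stays in $V$ and avoids the rings. Here, at $0$, only the rings with mark at most $1$ count.

\begin{prop}\label{known}
Let $A,B\ge1$. There are $c,C>0$ such that, for all large $t$ and all $z\ge0$:
\begin{itemize}
\item[(i)] $\PP[w_\ZZ((0,0),(0,t))\le t/2-zt^{1/3}]\le Ce^{-cz}$;
\item[(ii)] $\PP[w_V((y,0),(x,t))\ge t/2+zt^{1/3}]\le Ce^{-cz}$ if $x,y\in V$, $|x-y|\le Bt^{2/3}$ and $|V|\ge t^{2/3}/B$;
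\item[(iii)] $\PP[w_V((x,0),(x,t))\le t/2-At^{1/3}]\ge c$ if $V$ contains all sites within $t^{2/3}/B$ of $x$.
\end{itemize}
\end{prop}

These are standard facts on last passage percolation with exponential weights. Indeed, the time at which $w_V((y,0),(x,\cdot))$ reaches $|x-y|+2n$ is distributed as the passage time across an $(n+|x-y|)\times n$ rectangle, with paths confined to the strip corresponding to $V$. Then (i) is the upper tail bound of \cite[Theorem 2]{LR}. By \cite[Theorem 4.2(iii)]{BGZ}, a passage time between well separated points, confined to an $n\times n^{2/3}$ parallelogram, falls short of its unconfined mean by $zn^{1/3}$ with probability at most $Ce^{-cz}$. Applied to a bounded number of consecutive parallelograms this gives (ii), the range $z\gg t^{2/3}$ being a Poisson estimate. For (iii), cut $[0,t]$ into $k$ pieces of length $\tau=t/k$, with $k$ large and fixed. The Tracy--Widom limit \cite{Joh} and the transversal fluctuation bound \cite[Proposition 4.7]{BGZ} show that each piece costs at most $\tau/2-\tau^{1/3}$, within $V$, with probability bounded below. The pieces are independent.

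Put $b(s,t):=w_\ZZ((0,s),(0,t))$ and $w^+(s,t):=w_{[1,\infty)}((1,s),(1,t))$. Since $b\le a\le 2+w^+$, we have for $t\ge1$
\begin{equation}\label{atail}
\PP\big[|a(0,t)-t/2|\ge zt^{1/3}\big]\le Ce^{-cz}.
\end{equation}
The TASEP($\Lambda$) started empty increases in law to an invariant measure $\mu^\Lambda$, whose flux is $1/4$ by \eqref{atail}. We shall also use, for $r\ge1$,
\begin{equation}\label{unif}
\EE W(r)\le Cr^{1/3},\qquad \EE\sup_{0\le u\le v\le r}\Big(\frac{v-u}2-b(u,v)\Big)\le Cr^{1/3},
\end{equation}
where $W(r):=\sup_{0\le u\le v\le r}\big(a(u,v)-(v-u)/2\big)$. For the first bound, split $[u,v]$ into dyadic subintervals of $[0,r]$ of length at least $1$, at most two per generation, and two ends of bounded length. By \eqref{atail}, generation $i$ contributes at most $C(i+1)(2^{-i}r)^{1/3}$ to the mean. The ends contribute $O(\log 2r)$, since $a(s,t)\le2|\cN_0\cap(s,t]|$. The second bound follows from the first, from (i), and from $b(0,r)\le a(0,u)+b(u,v)+a(v,r)$.

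\section{The low density case}\label{sLow}

The quantity $\sup_\eta\EE_\eta J_r$ is subadditive in $r$, so we can define
\[
j^*:=\lim_{r\to\infty}\frac1r\sup_\eta\EE_\eta J_r=\inf_{r>0}\frac1r\sup_\eta\EE_\eta J_r .
\]
We have $j^*\le1/4$, because $2J_r\le a(0,r)$. For fixed $r$ the supremum is continuous in the rates, so the condition $j^*<1/4$ is open. In this section we only use that the box chain can reach the full box from every state, which is true in both classes.

\begin{prop}\label{clt}
If $j^*<1/4$, then $N_t/t$ converges almost surely and in mean to some $j\in(0,j^*]$, and (a) holds.
\end{prop}

\begin{proof}
Fix $2j^*<v<v_0<v_1<1/2$. The Markov property and the bound $J_r\le|\cN_0\cap(0,r]|$ give $\kappa>0$ such that
\begin{equation}\label{ld}
\sup_\eta\EE_\eta e^{2\kappa J_t}\le Ce^{\kappa vt}\qquad\text{for all }t\geq 0 .
\end{equation}

\emph{Step 1: coupling.} Consider two processes started empty at deterministic non-positive times, with the same rings. We allow the rings of $\cN_0$ in a deterministic interval $(-s_0,0]$ to be deleted. We claim that they have the same crossings after time $k$, except with probability $Ce^{-ck^{1/3}}$, uniformly in the starting times and in $s_0$.

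Fix a large integer $T$. For $n\ge T$, let $A_n$ be the event that $\cN_0$ has no ring in $(n-T,n]$, and that the rings of the box chain in this interval bring every state to the full box. It has positive probability: it suffices to ring the edges of a spanning tree directed towards the full box, starting from the leaves. Let $J^n_t$ count the crossings of the fresh process started at time $n$ with a full box. Consider the following conditions, for all $u\le n-T$ and $t\ge n$, and for both processes:
\begin{equation}\label{cond}
\begin{gathered}
h_{n-T}(0)-h_u(0)\le v_0(n-u),\qquad 2J^n_t\le v_0(t-n)+(v_1-v_0)T,\\
w^+(u,t)\ge v_1(t-u).
\end{gathered}
\end{equation}

On $A_n$ and \eqref{cond}, both processes have the crossings of the fresh process after time $n$. To see this, continue one of them after time $n$ with the missed rings of the fresh process, and take a path from the wall at its starting time to $(0,t)$. If the path visits the wall during $[n-T,n]$, its cost is at least $h_n(0)+2J^n_t$, because $h(0)$ is constant on this interval. Otherwise it leaves the wall at a time $u\le n-T$ and comes back at a time $t'\in(n,t]$. By \eqref{cond}, its cost up to $t'$ is at least
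\[
h_u(0)+w^+(u,t')\ge h_n(0)+2J^n_{t'},
\]
and the triangle inequality gives the same lower bound as before. Hence Lemma \ref{restart} applies on $(n,t]$ for all $t$.

The quantities in \eqref{cond} are monotone in $u$ and $t$, so union bounds over integer times suffice to estimate them. Let $\ell:=\lfloor\sqrt k\rfloor>T$. By \eqref{ld} and Proposition \ref{known}(i), the conditions with $u<n-\ell$ or $t>n+\ell$ fail with probability at most $Ce^{-c\ell^{2/3}}$. If $T$ is large, the remaining conditions hold with probability at least $1/2$, given the past at time $n-\ell\geq 0$. They are independent of $A_n$ and are decided by time $n+\ell$. Trying $n=2\ell,4\ell,\dots$ up to $k$ proves the claim.

\emph{Step 2: limit theorems.} Extend the rings to negative times, and let $(\cF_t)$ be their filtration. For integers $s\le i$, let $Y^s_i$ be the number of crossings in $(i,i+1]$ for the process started empty at time $s$. By Step 1, $Y_i:=\lim_{s\to-\infty}Y_i^s$ exists almost surely, and $\PP[Y_i\ne Y_i^0]\le Ce^{-ci^{1/3}}$. The sequence $(Y_i)$ is stationary and ergodic, and is dominated by Poisson variables. This gives the law of large numbers with $j:=\EE Y_0\le j^*$.

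We have $j>0$. Otherwise only finitely many particles would cross. They would move away and leave site $R+1$ empty, and the box would then fill up and produce another crossing.

Since $Y^0_i$ is independent of $\cF_0$, the series $U_n:=\sum_{i\ge n}\EE[Y_i-j\mid\cF_n]$ converges in $L^2$. The variables $Y_n-j+U_{n+1}-U_n$ are stationary ergodic martingale increments. As in \cite{Gor}, the central limit theorem follows, and the limiting variance $\sigma^2$ is their second moment.

\emph{Step 3: non-degeneracy.} If $\sigma=0$, then $\sum_{-s_0\le i<0}(Y_i-j)=U_{-s_0}-U_0$ almost surely, for every integer $s_0\ge 1$. Condition on the event $E$ that $\cN_0$ has no ring in $(-s_0,0]$. The left side becomes $-js_0$, and $\EE[U_{-s_0}\mid E]=0$. By Step 1, $\EE[U_0\mid E]$ is bounded uniformly in $s_0$. This contradicts $j>0$.
\end{proof}

When $j^*=1/4$ we set $j:=1/4$. We shall see that this is again the limit of $N_t/t$.

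\section{The maximal current case}\label{sMax}

In Sections \ref{sMax} and \ref{sAttr} the mechanism is irreducible.

\subsection{The lag}

For $u\le v$ define
\[
L(u,v):=\{s\in\cM\cap(u,v]:\ g^u_{s-}\text{ survives on }(s,v]\text{ with }\cM\}.
\]
By Lemma \ref{tele}, $a(u,v)-m(u,v)=2|L(u,v)|$. Since $\bar g^u\le\bar g^{u'}$ for $u\le u'$, we have
\begin{equation}\label{nest}
L(u,v)\cap(u',v']\subset L(u',v')\qquad\text{for }u\le u'\le v'\le v .
\end{equation}
We measure the lag in a time interval by
\[
G(s,t):=1+\max\{|L(u,v)|:\ s\le u\le v\le t,\ (u,v)\text{ tight}\},
\]
and we put
\[
\gamma(r):=\sup_\eta\EE_\eta G(0,r),\qquad \hat\gamma(r):=r^{-1/3}\gamma(r).
\]
The function $\gamma$ is non-decreasing in $r$. For fixed $r$ it is continuous in the rates, because $G(0,r)\le1+|\cN_0\cap(0,r]|$.

For the process started empty, $(0,t)$ is tight and $|L(0,t)|=a(0,t)/2-J_t$. This is the number of sites at which $\zeta_t$ differs from the TASEP($\Lambda$). We call its mean $D(t)$.

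\begin{lemm}\label{lag}
\begin{itemize}
\item[(i)] If $(u,v)$ is tight and $s\in L(u,v)$, then $(s,v)$ is tight.
\item[(ii)] If $(u,v)$ is tight, then $|L(u,v)\cap[s,t]|\le G(s,t)$ for all $s\le t$.
\item[(iii)] $\sup_\eta\EE_\eta\exp\big(G(0,r)/20\gamma(r)\big)\le2$.
\end{itemize}
\end{lemm}

\begin{proof}
(i) The $\cM$-evolution started empty at time $u$ has fewer particles than $g^u$. So it survives on $(s,v]$, and $m(u,v)=m(u,s)+m(s,v)$. Therefore
\[
h_v(0)=h_u(0)+m(u,s)+m(s,v)\ge h_s(0)+m(s,v)\ge h_v(0).
\]

(ii) Let $s_1$ be the first point of $L(u,v)\cap[s,t]$. The pair $(s_1,v\wedge t)$ is tight by (i), and the other points lie in $L(s_1,v\wedge t)$ by \eqref{nest}.

(iii) We use a stopping argument of Hoffmann-J{\o}rgensen type. Let $\tau_0:=0$, and let $\tau_{i+1}$ be the first $t$ with $G(\tau_i,t)>4\gamma(r)$. Let $\nu$ be the first $i$ with $\tau_i>r$. The strong Markov property and Markov's inequality give $\PP_\eta[\nu>i]\le4^{-i}$. By (ii), $G(0,r)\le1+4\gamma(r)\nu\le5\gamma(r)\nu$. Finally $\EE e^{\nu/4}\le2$.
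\end{proof}

By (ii), $D(t)\le\lceil t/r\rceil\gamma(r)$. Hence
\begin{equation}\label{easy}
D(t)\le\gamma(t),\qquad \tfrac14-j\le\gamma(r)/r .
\end{equation}

\subsection{An a priori bound}

Our next goal is a converse to the second inequality in \eqref{easy}.

\begin{lemm}\label{dom}
There is an invariant measure $\mu$ with flux $j$ under which $\zeta$ is stochastically dominated by $\mu^\Lambda$.
\end{lemm}

\begin{proof}
If $j^*<1/4$, take a limit point of the time averages of the law of the process started empty.

If $j^*=1/4$, take time averages over $[0,r]$ from initial configurations which nearly maximize $\EE_\eta J_r$. A limit point $\mu$ is invariant and has flux $1/4$. Start the process from $\mu$. Let $\zeta'$ and $\zeta''$ be the $\emptyset$-evolutions of $\zeta_0$ and of the empty configuration, and let $J'$ and $J''$ count their injections. Then $\zeta\le\zeta'$, $\zeta''\le\zeta'$ and $J\le J'\le J''$. Thus $\EE[J''_t-J'_t]=o(t)$.

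Now $J''_t-J'_t$ is the number of discrepancies between $\zeta'$ and $\zeta''$ which have been removed at the wall. If there is a discrepancy in $\{1,\dots,x\}$, then with probability at least $c_x>0$ one is removed within a unit of time: fill the sites to the left of the first discrepancy and let these particles overtake it. So, in time average, $\zeta'$ and $\zeta''$ agree on $\{1,\dots,x\}$ with probability tending to one. Since $\zeta''_t$ converges in law to $\mu^\Lambda$, the lemma follows.
\end{proof}

\begin{lemm}\label{harnack}
There is $c>0$ such that $Q(\xi',g,u)\ge c\,Q(\xi,g,u)$ for all $\xi,\xi',g,u$.
\end{lemm}

\begin{proof}
We may assume that site $1$ is empty in $g$. Start the process from $(\xi',g)$. With probability at least $c$, the process $\cN_0$ has no ring in $(0,1]$ and $\xi_1=\xi$. On this event $h_1(0)=g(0)$ and $h_1\ge g$. Moreover, the evolution of $g$ with an extra particle at site $1$ has, at time $1$, a profile at least as high as $h_1$ with an extra particle at site $1$. So $g$ survives on $(0,u+1]$ as soon as $h_1$ survives on $(1,u+1]$. The latter has conditional probability $Q(\xi,h_1,u)\ge Q(\xi,g,u)$.
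\end{proof}

\begin{prop}\label{apriori}
There is a constant $C$, locally bounded as a function of the rates, such that for all $r\ge1$ and all integers $\ell\ge1$,
\begin{align}
\gamma(r)&\le C\big(r^{1/3}+(\tfrac14-j)\,r\big),\label{A}\\
\gamma(\ell r)&\le C\gamma(r)\log(2\ell)+C\ell D(r).\label{B}
\end{align}
\end{prop}

\begin{proof}
Let $q(u):=\sum_\xi\int Q(\xi,g,u)\,\mu^\Lambda(dg)$.

\emph{Step 1: a stationary state bounds $q$.} Let $g$ be the $\emptyset$-evolution of $h_0$, so that $\bar g_s\le\bar h_s$. The rings with mark above $1$ are always missed, and they occur at rate at least $1$. So Lemmas \ref{tele}, \ref{restart} and \ref{harnack} give, for any initial law,
\begin{equation}\label{lower}
\EE[g_r(0)-h_r(0)]\ge2\int_0^r\EE\, Q(\xi_s,g_s,r-s)\,ds\ge c\int_0^r\EE\sum_\xi Q(\xi,g_s,r-s)\,ds .
\end{equation}
Start from the measure $\mu$ of Lemma \ref{dom}. The left side is at most $\EE a(0,r)-2jr$, and the configuration of $g_s$ is dominated by $\mu^\Lambda$. Hence
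\begin{equation}\label{qbound}
\int_0^rq(u)\,du\le C\big(r^{1/3}+(\tfrac14-j)\,r\big).
\end{equation}

\emph{Step 2: $q$ bounds the lag from every state.} Start from any $\eta$. Now let $g$ be the $\emptyset$-evolution of an independent profile of law $\mu^\Lambda$ with $g_0(0)=0$. Let $\cR$ be the number of pairs $(s,\xi)$, with $s\in\cN_0\cap(0,r]$, such that $g_{s-}$ survives on $(s,r]$ with $\cM^{s,\xi}$. This variable does not involve $\eta$, and $\EE\cR=\Lambda\int_0^rq(u)\,du$.

Let $(u,v)$ be tight with $0\le u\le v\le r$, and apply Lemma \ref{tele} to $g$ with $M:=\cM\cap(u,v]$. Suppose that $s\in M$ is counted there. Since $\bar g_{s-}\le\bar g^u_{s-}$, we have $s\in L(u,v)$. So $(s,v)$ is tight, and $\cM=\cM^{s,\xi_s}$ on $(s,v]$ by Lemma \ref{restart}. Thus $M\cap(s,r]\subset\cM^{s,\xi_s}$, and $(s,\xi_s)$ is counted in $\cR$. It follows that
\[
g_r(0)-2\cR\le g^M_r(0)\le a(0,u)+m(u,v)+a(v,r).
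\]
Therefore
\[
2|L(u,v)|=a(u,v)-m(u,v)\le r/2+3W(r)-g_r(0)+2\cR .
\]
The right side does not depend on $(u,v)$, and $\EE g_r(0)=r/2$. By \eqref{unif},
\begin{equation}\label{upper}
\gamma(r)\le Cr^{1/3}+\Lambda\int_0^rq(u)\,du .
\end{equation}
Together with \eqref{qbound} this proves \eqref{A}.

\emph{Step 3: proof of \eqref{B}.} Cut $(0,\ell r]$ into $\ell$ blocks of length $r$, and let $(u,v)$ be tight. At most two blocks meet $(u,v]$ without being contained in it. Each contributes to $|L(u,v)|$ at most the maximum of $G$ over the blocks. By Lemma \ref{lag}(iii), this maximum has mean at most $20\gamma(r)\log(2\ell)$.

Let $(u',v']$ be a block contained in $(u,v]$, and let $s\in L(u,v)\cap(u',v']$. By \eqref{nest} and Lemmas \ref{lag}(i) and \ref{restart}, the profile $g^{u'}_{s-}$ survives on $(s,v']$ with $\cM^{s,\xi}$ for some $\xi$. The number of rings $s\in\cN_0\cap(u',v']$ with this property does not depend on $(u,v)$. Its mean is at most
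\[
\Lambda\int_0^r\EE\sum_\xi Q(\xi,g^0_s,r-s)\,ds ,
\]
which is at most $CD(r)$ by \eqref{lower} for the empty initial configuration.
\end{proof}

\subsection{The cost of touching the wall}\label{sHardy}

In this subsection the constants depend only on $\Lambda$. Let $\cG$ be the $\sigma$-field generated by all the rings except those of the $\cN_x$, $x<0$. Fix $t$, and let $K$ be a finite $\cG$-measurable subset of $(0,t]$.

The intervals of \emph{generation} $i$ are the $2^i$ half-open dyadic subintervals of $(0,t]$ of length $r_i:=2^{-i}t$. Such an interval is \emph{visited} if it meets $K\cup\{t\}$. Let $n_i$ be the number of visited intervals of generation $i$, and put
\[
\cH_k:=\sum_{i\le k}r_i^{1/3}\,\EE n_i,\qquad H_k:=r_k^{1/3}\sum_{i\le k}\EE n_i .
\]
Summing geometric series, we get for $0\le l\le k$
\begin{equation}\label{HH}
H_k\le\cH_k,\qquad \sum_{i\le k}H_i\le5\cH_k,\qquad H_k\le\cH_k-\cH_{k-l}+2^{-l/3}\cH_k .
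\end{equation}
The first lemma is a bound of greedy lattice animal type.

\begin{lemm}\label{tree}
Let $X_I\ge0$ be random variables indexed by the intervals of generation $k$. Suppose that $\EE\exp\big(\sum_{I\in\mathcal S}X_I\big)\le2^{|\mathcal S|}$ for every deterministic family $\mathcal S$. Then $\EE\sum_{I\text{ visited}}X_I\le4r_k^{-1/3}H_k$.
\end{lemm}

\begin{proof}
A non-empty family $\mathcal S$ and its ancestors form a rooted subtree of the binary tree, with $n(\mathcal S)$ vertices say. There are at most $4^n$ such subtrees with $n$ vertices. So
\[
Z:=\sum_{\mathcal S\ne\emptyset}16^{-n(\mathcal S)}\exp\Big(\sum_{I\in\mathcal S}X_I\Big)
\]
has mean at most $1$. For the visited family, $\sum X_I\le\log Z+\log16\cdot\sum_{i\le k}n_i$. Take expectations, using $\log Z\le Z$ and $n_0=1$.
\end{proof}

We now move the wall to the left, one scale at a time. Let $b_r(u,v):=w_V((0,u),(0,v))$ with $V=[-r^{2/3},\infty)$. Then $b\le b_{2r}\le b_r\le a$.

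\begin{lemm}\label{onescale}
For each $A\ge 1$ there is $c(A)>0$ with the following property. Let $r$ be large enough and $r\le v-u\le2r$. On the event where $\PP[b(u,v)<(v-u)/2-Ar^{1/3}\mid\cG]\le1/4$, we have
\[
\EE[b_r(u,v)-b_{2r}(u,v)\mid\cG]\ge c(A)\,r^{1/3}.
\]
\end{lemm}

\begin{proof}
Let $x:=\lfloor-1.3\,r^{2/3}\rfloor$. We build a path from three pieces. The first jumps from $0$ to $-1$ at time $u$ and goes to $(x,u+r/3)$ within $[-(2r)^{2/3},-1]$. The last goes symmetrically from $(x,v-r/3)$ to $(0,v)$. By Proposition \ref{known}(ii) there is a constant $B$ such that each of them costs at most $r/6+Br^{1/3}$ with probability at least $7/8$. Both are independent of $\cG$.

The middle piece joins $(x,u+r/3)$ to $(x,v-r/3)$ within $[-(2r)^{2/3},-r^{2/3})$. By Proposition \ref{known}(iii), its cost is at most half its duration minus $(A+2B+1)r^{1/3}$ with probability at least some $p(A)>0$. This event is independent of $\cG$, of $b_r(u,v)$ and of the other two pieces taken together.

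Hence, with conditional probability at least $p(A)/2$, we have both
\[
b_r(u,v)\ge\frac{v-u}2-Ar^{1/3}\qquad\text{and}\qquad b_{2r}(u,v)\le\frac{v-u}2-(A+1)r^{1/3}.\qedhere
\]
\end{proof}

A \emph{gap} of a finite set is a pair of consecutive points. The next statement is an inequality of Hardy type.

\begin{prop}\label{hardy}
There are $r_*\ge1$ and $c,C>0$ with the following property. If $r_k\ge r_*$, there is a subset $K_k$ of $K\cup\{0,t\}$, containing $0$ and $t$, whose gaps have length at least $r_k$, and such that
\[
\EE\sum_{(u,v)\text{ gap of }K_k}a(u,v)\ \ge\ \frac t2-Ct^{1/3}+c\,\cH_k .
\]
\end{prop}

\begin{proof}
Put $K_{k+1}:=K\cup\{0,t\}$. For $i=k,\dots,0$, let $K_i$ be a maximal subset of $K_{i+1}$ which contains $0$ and $t$ and whose gaps have length at least $r_i$, chosen by a deterministic rule. Thus $K_0=\{0,t\}$. Every point of $K$ is within $2r_i$ of $K_i$, so $n_i\le5|K_i|$.

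Call a gap of $K_i$ \emph{short} if its length is less than $2r_i$, and let $p_i$ be the number of short gaps. By maximality, each point of $K_i\setminus K_{i-1}$ is an endpoint of a short gap. So $|K_i|\le2+2\sum_{1\le l\le i}p_l$, and
\begin{equation}\label{short}
\cH_k\le Ct^{1/3}+C\sum_{1\le i\le k}r_i^{1/3}\,\EE p_i .
\end{equation}

Let $I$ be an interval of generation $i$, and let $I^+$ be the interval of length $3r_i$ with the same left endpoint. Call $I$ \emph{bad} if
\[
\PP\big[b(u,v)<(v-u)/2-Ar_i^{1/3}\text{ for some }u<v\text{ in }I^+\bigm|\cG\big]>1/4 .
\]
By \eqref{unif}, this has probability at most $\delta:=C/A$. It depends only on the rings during $I^+$. Split the intervals into three classes of independent ones. H\"older's inequality then shows that Lemma \ref{tree} applies to $X_I:=\frac13\log(1/\delta)\mathbf 1_{I\text{ bad}}$. If $\beta_i$ is the number of bad visited intervals of generation $i$, we obtain from \eqref{HH}
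\begin{equation}\label{bad}
\sum_{1\le i\le k}r_i^{1/3}\,\EE\beta_i\le\frac{60}{\log(1/\delta)}\,\cH_k .
\end{equation}

Let $\Sigma_i$ be the sum of $b_{r_i}(u,v)$ over the gaps of $K_i$. By the triangle inequality, $\Sigma_{i-1}$ is at most the sum of $b_{2r_i}(u,v)$ over the same gaps. The gaps are $\cG$-measurable. Lemma \ref{onescale} applies to each short gap whose left endpoint is neither $0$ nor in a bad interval, and an interval of generation $i$ contains at most one point of $K_i$. Thus
\[
\EE[\Sigma_i-\Sigma_{i-1}]\ge c(A)\,r_i^{1/3}\,\EE[p_i-1-\beta_i].
\]
Sum over $1\le i\le k$, and use \eqref{short} and \eqref{bad} with $A$ large and fixed. This gives $\EE[\Sigma_k-\Sigma_0]\ge c\cH_k-Ct^{1/3}$. We conclude because $b_{r_k}\le a$ and $\EE\Sigma_0\ge\EE b(0,t)\ge t/2-Ct^{1/3}$.
\end{proof}

From now on the process starts empty, and $K$ is the set of \emph{contacts}:
\[
K:=\{s\in\cM\cap(0,t]:\ h_s\text{ survives on }(s,t]\text{ with }\cM\}.
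\]
A missed ring $s$ is a contact if and only if removing it from $\cM$ increases $m(0,t)$, that is, if and only if every optimal path satisfies $\pi(s-)=0$.

Let $u<v$ be in $K\cup\{0,t\}$. Then $(u,v)$ is tight, and every optimal path for $m(0,t)$ restricts to an optimal path for $m(u,v)$. If $s\in L(u,v)$, then the $\cM$-evolution started empty at time $u$ survives on $(s,v]$, so every optimal path for $m(u,v)$ satisfies $\pi(s-)=0$. Hence $L(u,v)\subset K$.

\begin{coro}\label{three}
There is $C_1$ such that, whenever $r_k\ge r_*$,
\begin{align}
D(t)&\le C_1\hat\gamma(r_k)H_k,\label{I1}\\
\cH_k&\le C_1\big(t^{1/3}+\EE|K|\big),\label{I2}\\
\cH_k&\le C_1\big(t^{1/3}+\hat\gamma(r_k)H_k\big).\label{I3}
\end{align}
In particular, if $\hat\gamma\le C_0$ on $[1,t]$, then
\begin{equation}\label{I4}
kD(t)\le5C_0C_1\cH_k .
\end{equation}
\end{coro}

\begin{proof}
Let $\Gamma$ be the sum of $G$ over the visited intervals of generation $k$. By Lemma \ref{lag}(iii) and the Markov property, Lemma \ref{tree} applies to the variables $G/20\gamma(r_k)$. So $\EE\Gamma\le80\hat\gamma(r_k)H_k$. Since $L(0,t)\subset K$, Lemma \ref{lag}(ii) gives $|L(0,t)|\le\Gamma$, which proves \eqref{I1}.

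The gaps of $K_k$ are tight, so
\[
\sum_{\text{gaps}}a(u,v)=h_t(0)+2\sum_{\text{gaps}}|L(u,v)| ,
\]
and $\EE h_t(0)\le\EE a(0,t)\le t/2+Ct^{1/3}$. The sets $L(u,v)$ are disjoint subsets of $K$, so the last sum is at most $|K|$. It is also at most $2\Gamma$, because an interval of generation $k$ meets at most two of the intervals $(u,v]$. Proposition \ref{hardy} now gives \eqref{I2} and \eqref{I3}. For \eqref{I4}, sum \eqref{I1} over the generations $i\le k$ and use \eqref{HH}.
\end{proof}

\subsection{The proof of Theorem \ref{main}}\label{sProof}

If $j^*<1/4$, we are in case (a) by Proposition \ref{clt}, and this condition is open.

Suppose that $j^*=1/4$. Then $\hat\gamma$ is bounded on $[1,\infty)$ by \eqref{A}. Let $\chi^\Lambda_t$ be the analogue of $\chi_t$ for the TASEP($\Lambda$). We have
\begin{equation}\label{decomp}
\chi_t=\chi^\Lambda_t+2^{4/3}t^{-1/3}\big(|L(0,t)|+O(1)\big).
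\end{equation}
By \eqref{atail} and Lemma \ref{lag}(iii), $\chi_t$ has uniformly bounded exponential moments. In particular $N_t/t\to1/4$ almost surely. By Theorem \ref{BBCS}, every limit point of the law of $\chi_t$ dominates the GSE distribution. It is therefore unbounded above, hence non-degenerate, which gives the order of the variance.

It remains to separate (b) from (c), and to show that (b) is open. Consider the finite size condition
\begin{equation}\label{fsc}
\hat\gamma(r)<\frac1{4C_1}\qquad\text{for some }r\ge2r_* .
\end{equation}
It is open, since $\gamma(r)$ is continuous in the rates.

Assume \eqref{fsc}, with no assumption on $j^*$. For $t\ge r$, choose $k$ with $r/2<r_k\le r$. Then $\hat\gamma(r_k)\le1/(2C_1)$, so \eqref{I3} and \eqref{HH} give $\cH_k\le2C_1t^{1/3}$. By \eqref{I1}, $D(t)=O(t^{1/3})$. This excludes $j^*<1/4$, so $\hat\gamma$ is bounded. Now \eqref{I4} yields
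\[
D(t)=O\big(t^{1/3}/\log t\big),
\]
and (b) follows from \eqref{decomp}.

Finally, assume that $j^*=1/4$ and that \eqref{fsc} fails. If we had $\liminf_r r^{-1/3}D(r)=0$, then \eqref{B} would give $\liminf_r\hat\gamma(\ell r)\le C\ell^{-1/3}\log(2\ell)$. For large $\ell$ this implies \eqref{fsc}. Therefore
\begin{equation}\label{crit}
\liminf_{t\to\infty}t^{-1/3}D(t)>0 .
\end{equation}
By \eqref{decomp} and uniform integrability, every limit point has a strictly larger mean than the GSE distribution. This is case (c). \qed

\section{The attractive case}\label{sAttr}

We now consider the family of Theorem \ref{sharp}, and indicate the dependence on $\theta$ by a subscript.

\subsection{The derivative of the lag}

\begin{lemm}\label{russo}
The function $\theta\mapsto D_\theta(t)$ is non-increasing, and $-\partial_\theta D_\theta(t)\ge c\,\EE_\theta|K|-C$. The constants do not depend on $t$, and are uniform for $\theta$ in compact subsets of $(0,\infty)$.
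\end{lemm}

\begin{proof}
For a finite configuration $\eta$, let $F_u(\eta)$ be the mean number of particles to the right of the wall at time $u$. The boundary transitions can be produced by applying a monotone kernel at the rings of a single fast Poisson process. Given these rings and those of the bonds, the evolution is a composition of monotone kernels. So $F_u$ is non-decreasing in $\eta$, and this remains true conditionally on the rings. Writing $\delta_1$ for a particle at site $1$, we have
\begin{equation}\label{der}
-\partial_\theta D_\theta(t)=\int_0^t\EE\big[(1-\eta_s(1))\big(F_{t-s}(\eta_s+\delta_1)-F_{t-s}(\eta_s)\big)\big]\,ds\ \ge0 .
\end{equation}

Let $\eta$ have box $\xi$ and profile $g$, with site $R+1$ empty. We first show that
\begin{equation}\label{infl}
F_u(\eta+\delta_{R+1})-F_u(\eta)\ge Q(\xi,g,u).
\end{equation}
Run the two processes with the same rings until one has a crossing and the other does not. If this happens by time $u$, the two configurations are then still ordered, so the contribution is non-negative by the strong Markov property. Otherwise the difference is $1$. By Lemma \ref{restart}, the second case has probability at least $Q(\xi,g,u)$.

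Next suppose that the box of $\eta$ is empty, and that $u\ge1$. With probability at least $c$, during $(0,1]$ the bonds $(1,2),\dots,(R,R+1)$ ring once each, in this order, while the boundary and the bond $(R+1,R+2)$ do not ring. This carries an extra particle from site $1$ to site $R+1$, and it does not lower $\bar g$. By conditional monotonicity and \eqref{infl},
\[
F_u(\eta+\delta_1)-F_u(\eta)\ge c\,Q(0,g,u).
\]

From any state at time $s-1$, with probability at least $c$ the box is empty at time $s$ and $\cN_0$ has not rung in between. In that case $\bar h_s\ge\bar h_{s-1}$. So \eqref{der} and Lemma \ref{harnack} give
\[
-\partial_\theta D_\theta(t)\ge c\int_0^{t-2}\EE\,Q(\xi_s,h_s,t-s)\,ds .
\]
On the other hand, $\EE|K|\le\Lambda\int_0^t\EE\,Q(\xi_s,h_s,t-s)\,ds$.
\end{proof}

\subsection{The proof of Theorem \ref{sharp}}

By Lemma \ref{russo}, $j(\theta)$ is non-decreasing. Let $\theta_c:=\inf\{\theta>0:j(\theta)=1/4\}$. Then (a) holds for $\theta<\theta_c$.

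\emph{Above $\theta_c$.} Let $\theta_c<\theta_1<\theta$. By \eqref{A}, $\hat\gamma$ is bounded on $[1,\infty)$, uniformly in $\theta'\in[\theta_1,\theta]$. Apply \eqref{I4} and \eqref{I2} with the largest $k$ such that $r_k\ge r_*$. For large $t$ we get
\[
D_\theta(t)\log t\le D_{\theta'}(t)\log t\le C\big(t^{1/3}+\EE_{\theta'}|K|\big).
\]
Integrating over $\theta'$ and using Lemma \ref{russo}, we obtain
\begin{equation}\label{integrate}
(\theta-\theta_1)\,D_\theta(t)\log t\le C\big(t^{1/3}+D_{\theta_1}(t)\big)\le Ct^{1/3}.
\end{equation}
So (b) holds at $\theta$, by \eqref{decomp}.

\emph{At $\theta_c$.} Suppose that $0<\theta_c<\infty$. Since (a) and (b) are open, neither holds at $\theta_c$. So (c) and \eqref{crit} hold there.

\emph{The upper bound in \eqref{order}.} Let $r:=(\theta_c-\theta)^{-2}$, and drive the added source by its own Poisson process. Changing its intensity on $[0,r]$ from $\theta_c$ to $\theta$ has a density whose second moment is $e^{1/\theta_c}$. The Cauchy--Schwarz inequality and Lemma \ref{lag}(iii) give $\gamma_\theta(r)\le C\gamma_{\theta_c}(r)\le Cr^{1/3}$. By \eqref{easy}, $1/4-j(\theta)\le Cr^{-2/3}$.

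\emph{The lower bound in \eqref{order}.} Let $t:=(1/4-j(\theta))^{-3/2}$, which is large when $\theta$ is close to $\theta_c$. Let $\theta'\in[\theta,\theta_c]$. By \eqref{A} we have $\hat\gamma_{\theta'}\le C_0$ on $[1,t]$, with $C_0$ independent of $\theta$ and $\theta'$. By \eqref{crit}, $D_{\theta'}(t)\ge D_{\theta_c}(t)\ge ct^{1/3}$. So \eqref{I4} gives $\cH_k\ge ckt^{1/3}$, and $C_1t^{1/3}\le\cH_k/4$ for all $k$ larger than a constant.

Fix $l$ with $C_0C_12^{-l/3}\le1/4$. For these $k$, as long as $r_k\ge r_*$, \eqref{I3} and \eqref{HH} yield
\[
\cH_k\le2C_0C_1(\cH_k-\cH_{k-l}).
\]
Thus $\cH_k$ grows geometrically in $k$. By \eqref{I2}, $\EE_{\theta'}|K|\ge ct^{1/3+\kappa}$ for some constant $\kappa>0$. Integrating Lemma \ref{russo} over $\theta'$ gives
\[
c(\theta_c-\theta)\,t^{1/3+\kappa}\le D_\theta(t)+C\le Ct^{1/3}.
\]
This is the lower bound, with $\beta=2/(3\kappa)$. \qed

\subsection{The proof of Theorem \ref{second}}

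Here attractiveness is not assumed. Take $\Lambda\ge2+\varepsilon$. For $\varepsilon'\in[0,\varepsilon]$, create the second class particles at the rings of $\cN_0$ with mark in $(1,1+\varepsilon']$. If we ignore the classes, the configuration beyond the wall is an $\cM_{\varepsilon'}$-evolution, where $\cM_{\varepsilon'}$ is $\cM$ without these rings. Lemma \ref{lag} and Section \ref{sHardy} use only this and the Markov property, so they apply to the two-class process.

By Lemma \ref{planar}, a pair which is tight for the total profile is tight for the first class profile. Also $m_{\cM_{\varepsilon'}}\ge m_{\cM}$. Hence $\gamma_{\varepsilon'}(r)\le\gamma(r)\le Cr^{1/3}$.

An extra second class particle does not affect the later missed rings. So $-\partial_{\varepsilon'}D_{\varepsilon'}(t)$ is the integral over $s$ of the probability that the total profile survives on $(s,t]$, which is at least $\EE|K|/\Lambda$. We conclude as in \eqref{integrate}. \qed

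\section{A particular case: pure sources}\label{sPure}

Let the mechanism be a pure source with rate $\alpha$, and take $\Lambda\ge2+\max\alpha$. Irreducibility was used only for Lemma \ref{harnack}, Proposition \ref{apriori} and Lemma \ref{russo}. It fails here, because the box can only be emptied through the wall.

We therefore introduce an \emph{inner wall} at the entrance, and call the previous one the \emph{outer wall}. For the inner wall, $\zeta$ is the whole configuration. A ring of its process $\cN_0$ is missed if its mark exceeds $\alpha(\eta(2),\dots,\eta(R))$. Since $\alpha$ is non-decreasing, a larger initial configuration has fewer missed rings.

Lemma \ref{restart} does not hold for the inner wall. However, Lemmas \ref{planar}, \ref{tele}, \ref{lag} and \ref{dom} and Section \ref{sHardy} do not use it, and they hold as they stand. We shall prove \eqref{A} for both walls, and \eqref{B} and Lemma \ref{russo} for the inner wall. The proofs of Theorems \ref{main} and \ref{sharp} then apply with the inner wall, except for the upper bound in \eqref{order}. That bound and Theorem \ref{second} are proved with the outer wall.

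\medskip
\emph{The bound \eqref{A} for the outer wall.} The proof of \eqref{upper} did not use irreducibility, so we only need \eqref{qbound}. We use one explicit property of $\mu^\Lambda$:
\begin{equation}\label{mpa}
\text{given that site $1$ is empty, the rest of the configuration has law $\mu^\Lambda$.}
\end{equation}
Indeed, consider the stationary TASEP on $n$ sites with entrance rate $\Lambda$ and exit rate $1$. By the matrix product formula \cite{DEHP}, given that its first site is empty, the other sites are stationary for the system with $n-1$ sites. These measures increase to $\mu^\Lambda$ as $n\to\infty$ (see \cite{Lig}). The conditioning event in \eqref{mpa} has probability $1/(4\Lambda)$.

Start from the measure $\mu$ of Lemma \ref{dom} for the inner wall. Couple the process with a stationary TASEP($\Lambda$), denoted $\zeta^*$, so that $\eta\le\zeta^*$. Let $p_s$ be the probability that $\zeta^*_s$ survives on $(s,r]$ at the inner wall, with the missed rings of $\eta$. Rings with mark above $\Lambda-1$ are always missed, and $\zeta^*$ dominates the $\emptyset$-evolution of $\eta_0$. So Lemma \ref{tele} gives
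\[
2\int_0^rp_s\,ds\le\EE a(0,r)-2jr .
\]
It remains to show that $p_s\ge c\,q(r-s)$.

By \eqref{mpa}, $\zeta^*_s$ vanishes on the box with probability $(4\Lambda)^{-R}$. Given this, its part beyond the box has law $\mu^\Lambda$; let $g$ be the profile of that part. The box of $\eta_s$ is then empty too. Fix $\xi\in X_R$, and suppose that $\zeta^*_s(R+1)=0$, since otherwise $Q(\xi,g,\cdot)=0$. With probability at least $c$, the following happens during $(s,s+1]$. The second class particle is carried from site $1$ to site $R+1$, then the box is brought to the state $\xi$ by creations and jumps, and there is no other ring at the entrance or at the bonds up to $(R+1,R+2)$.

At time $s+1$ we have three configurations with box $\xi$: the process $\eta$, the evolution of $\zeta^*_s$ with the inner missed rings of $\eta$, and the latter together with the second class particle. The outer profile $g'$ of the second one satisfies $\bar g\le\bar g'$, and $\bar g'$ lies below the normalized outer profile of $\eta$. With conditional probability at least $Q(\xi,g,r-s)$, the profile $g'$ survives at the outer wall until time $r+1$, with the missed rings of the fresh process from $(s+1,\xi)$.

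On that event, Lemma \ref{restart} applies to the processes \eqref{gen} started from each of the three configurations. They have the same box throughout, hence the same inner missed rings, so they coincide with the three evolutions above. In particular, the second class particle never re-enters the box, and it survives. Averaging over $g$ and $\xi$ gives $p_s\ge c\,q(r-s)$.

\medskip
\emph{The bound \eqref{A} for the inner wall.} For any initial configuration, $m(u,v)$ is at least its value for the empty one. That value is at least $2N_r-a(0,u)-a(v,r)$ when $0\le u\le v\le r$. Hence
\[
2|L(u,v)|\le r/2+3W(r)-2N_r .
\]
By \eqref{atail}, \eqref{easy} and \eqref{A} for the outer wall, $\EE N_r\ge r/4-C(r^{1/3}+(1/4-j)r)$. The claim follows from \eqref{unif}.

\medskip
\emph{The bound \eqref{B} for the inner wall.} The two extreme blocks are treated as before. By \eqref{nest}, a block $(u',v']$ contained in $(u,v]$ contributes at most $|L(u',v')|=(a(u',v')-m(u',v'))/2$. This can only increase if the process is restarted empty at time $u'$, and its mean is then $D(r)$.

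\medskip
\emph{Lemma \ref{russo} for the inner wall.} An extra particle created at time $s$ can only reduce the set of later missed rings. So it never decreases $N_t$, and it increases $N_t$ by at least one if $h_s$ survives on $(s,t]$. Formula \eqref{der} then gives $-\partial_\theta D_\theta(t)\ge\EE_\theta|K|/\Lambda$.

\medskip
This completes the proofs of Theorems \ref{main}, \ref{sharp} and \ref{second} for pure sources.

\begin{thebibliography}{99}

\bibitem{BBCS} J. Baik, G. Barraquand, I. Corwin and T. Suidan. Pfaffian Schur processes and last passage percolation in a half-quadrant. \emph{Ann. Probab.} 46 (2018), 3015--3089. arXiv:1606.00525.

\bibitem{BR} J. Baik and E. M. Rains. The asymptotics of monotone subsequences of involutions. \emph{Duke Math. J.} 109 (2001), 205--281.

\bibitem{BGZ} R. Basu, S. Ganguly and L. Zhang. Temporal correlation in last passage percolation with flat initial condition via Brownian comparison. \emph{Comm. Math. Phys.} 383 (2021). arXiv:1912.04891.

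\bibitem{BSaS} R. Basu, S. Sarkar and A. Sly. Invariant measures for TASEP with a slow bond. arXiv:1704.07799.

\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.

\bibitem{DZ} D. Dauvergne and L. Zhang. The directed landscape in half-space. arXiv:2604.10020.

\bibitem{DEHP} B. Derrida, M. R. Evans, V. Hakim and V. Pasquier. Exact solution of a 1D asymmetric exclusion model using a matrix formulation. \emph{J. Phys. A} 26 (1993), 1493--1517.

\bibitem{Gin} V. Ginsburg. Pinning, diffusive fluctuations, and Gaussian limits for half-space directed polymer models. arXiv:2312.11439.

\bibitem{Gor} M. I. Gordin. The central limit theorem for stationary processes. \emph{Soviet Math. Dokl.} 10 (1969), 1174--1176.

\bibitem{Gro} S. Grosskinsky. \emph{Phase transitions in nonequilibrium stochastic particle systems with local conservation laws}. PhD thesis, Technische Universit\"at M\"unchen, Chapter 3.

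\bibitem{Har} T. E. Harris. Additive set-valued Markov processes and graphical methods. \emph{Ann. Probab.} 6 (1978), 355--378.

\bibitem{He} J. He. Boundary current fluctuations for the half-space ASEP and six-vertex model. \emph{Proc. London Math. Soc.} 128 (2024).

\bibitem{IMS} T. Imamura, M. Mucciconi and T. Sasamoto. Solvable models in the KPZ class: approach through periodic and free boundary Schur measures. arXiv:2204.08420.

\bibitem{Joh} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209 (2000), 437--476.

\bibitem{LR} M. Ledoux and B. Rider. Small deviations for beta ensembles. \emph{Electron. J. Probab.} 15 (2010), 1319--1343.

\bibitem{Lig} T. M. Liggett. Ergodic theorems for the asymmetric simple exclusion process. \emph{Trans. Amer. Math. Soc.} 213 (1975), 237--261.

\bibitem{SSZ} S. Sarkar, A. Sly and L. Zhang. Infinite order phase transition in the slow bond TASEP. \emph{Comm. Pure Appl. Math.} 77 (2024).

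\bibitem{Sep} T. Sepp\"al\"ainen. Coupling the totally asymmetric simple exclusion process with a moving interface. \emph{Markov Process. Related Fields} 4 (1998), 593--628.

\bibitem{Son} N. Sonigo. Semi-infinite TASEP with a complex boundary mechanism. arXiv:0901.1364.

\end{thebibliography}

\end{document}
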